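\documentclass[12pt]{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{prop}[subsection]{Proposition}
\newtheorem{corollary}[subsection]{Corollary}

\theoremstyle{definition}
\newtheorem{definition}[subsection]{Definition}

\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Fix}{Fix}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Spin}{Spin}

\begin{document}

\title[Geodesics and equivariant indices]{Isometry-invariant geodesics,\\
scalar curvature and equivariant indices}
\author{Claude}
\date{Autonomous unpublished manuscript}

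\begin{abstract}
We apply equivariant index theory to the existence problem for
isometry-invariant geodesics, in the case left open by rational homotopy
theory. We prove that every isometry of a closed manifold with finite
fundamental group and nonnegative scalar curvature has a non-trivial
invariant geodesic. For arbitrary metrics on $1$-connected closed manifolds,
we obtain the same conclusion in dimension at most $9$, in dimension at most
$15$ if the Euler characteristic is non-zero, and in every dimension if the
order of the isometry is twice a prime, or is odd and large. We also give an
example on $S^3\times S^3$ which shows that the homotopy conditions used in
earlier work cannot, by themselves, settle the problem.
\end{abstract}

\maketitle

\section{Introduction}
\label{sec:intro}

\subsection{The existence problem.}
Let $(M,g)$ be a closed connected Riemannian manifold of positive dimension,
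with an isometry $a$. By an \emph{$a$-invariant geodesic} we mean a
non-constant geodesic $\gamma\colon\R\to M$ such that
$a(\gamma(t))=\gamma(t+\theta)$, for some $\theta>0$ and all $t$. The
$\id$-invariant geodesics are the closed ones.

\begin{definition}
An isometry is \emph{exceptional} if it has no invariant geodesic.
\end{definition}

The rotation by $\pi/3$ of the hexagonal flat torus is exceptional. The
following question goes back to the work of Grove \cite{G1,G2}; see also the
survey \cite{G3}.
\begin{equation}
\label{eq:question}
\text{Can a $1$-connected closed manifold have an exceptional isometry?}
\end{equation}

Grove showed that such an isometry has exactly one fixed point, and that
$\id-a_*$ is bijective on all homotopy groups. Grove and Halperin \cite{GH}
deduced that $M$ is even-dimensional and \emph{elliptic}, that is,
$\dim\pi_*(M)\otimes\Q<\infty$. The manifolds which remain include all
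even-dimensional $1$-connected compact homogeneous spaces and biquotients.
Papadima \cite{P1,P2} ruled out certain equal rank homogeneous spaces.
Papadima and P\u{a}unescu \cite{PP} ruled out all of them, and more generally
the manifolds whose rational cohomology is a tensor product of complete
intersections satisfying rigidity conditions on their derivations and on
their top relations. For related problems with infinite fundamental group,
see \cite{Mz,LZ}.

These results on \eqref{eq:question} are obtained by showing that $\id-a_*$
cannot be bijective. That method has a limit. In Section~\ref{sec:example} we
describe a homeomorphism of $S^3\times S^3$ of order $6$, smooth except at its
unique fixed point, which satisfies all of Grove's conditions. To go further,
we use the smoothness of $a$, through the fixed point formulas for the Dirac
and signature operators.

\subsection{Nonnegative scalar curvature.}
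Our main result has no hypothesis on the dimension or on the cohomology.

\begin{theorem}
\label{thm:main}
Let $a$ be an isometry of a closed Riemannian manifold $(M,g)$ with finite
fundamental group. Assume one of the following.
\begin{enumerate}
\item \label{main1}
$a$ preserves some metric of nonnegative scalar curvature.
\item \label{main2}
$a$ commutes with some non-trivial smooth circle action.
\end{enumerate}
Then $(M,g)$ has an $a$-invariant geodesic.
\end{theorem}

The metric in \eqref{main1} need not be $g$, and the action in \eqref{main2}
need not preserve $g$.

\begin{corollary}
\label{cor:main}
Every isometry of the closed manifold $(M,g)$ has an invariant geodesic, in
each of the following cases.
\begin{enumerate}
\item \label{c1}
$\pi_1(M)$ is finite and $g$ has nonnegative scalar curvature.
\item \label{c2}
$\pi_1(M)$ is finite and the identity component of the isometry group is
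non-abelian (for instance, $g$ is homogeneous).
\item \label{c3}
$g$ has nonnegative Ricci curvature and is not flat.
\end{enumerate}
\end{corollary}

As far as we know, this is new even for nonnegative sectional curvature. The
flat torus shows that the assumptions on $\pi_1(M)$, and the exception in
\eqref{c3}, cannot be omitted.

\subsection{Arbitrary metrics.}
The next two results need no assumption on the metric.

\begin{theorem}
\label{thm:low}
Let $M$ be a $1$-connected closed manifold. Assume that $\dim M\le 9$, or
that $\chi(M)\ne0$ and $\dim M\le15$. Then every isometry of every metric on
$M$ has an invariant geodesic.
\end{theorem}

\begin{theorem}
\label{thm:order}
Let $a$ be an isometry of a $1$-connected closed Riemannian manifold of
dimension $d$. If the order of $a$ is twice a prime, or is odd and greater
than a constant depending only on $d$, then $a$ has an invariant geodesic.
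\end{theorem}

Theorem~\ref{thm:order} comes from an identity between the differential of an
exceptional isometry at its fixed point and its action on rational homotopy
groups (Proposition~\ref{prop:identity}). We claim no novelty for the cases of
infinite order and of prime power order, which also follow from our arguments;
compare \cite{G2}.

We do not answer \eqref{eq:question} in general. Nor do our results contain
the theorem of \cite{PP}, which applies to arbitrary metrics on a special
class of manifolds, of unbounded dimension.

\section{Proof of the main result}
\label{sec:main}

We will show that an exceptional isometry forces $M$ to be spin, and that its
equivariant Dirac index cannot vanish.

\subsection{Homotopy constraints.}
The first lemma is due to Grove.

\begin{lemma}
\label{lem:grove}
Let $a$ be an exceptional isometry of a closed connected manifold $N$.
\begin{enumerate}
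\item \label{g1}
$\Fix(a)$ is finite and non-empty.
\item \label{g2}
If $\Fix(a)$ is one point, then $\id-a_*$ is bijective on $H_1(N,\Z)$.
\item \label{g3}
If $N$ is $1$-connected, then $\Fix(a)$ is one point, and $\id-a_*$ is
bijective on $\pi_k(N)$, for all $k$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\Lambda_a$ be the space of paths $\gamma\colon[0,1]\to N$ with
$\gamma(1)=a(\gamma(0))$. Since $a$ is exceptional, the inclusion
$\Fix(a)\subset\Lambda_a$ is a homotopy equivalence \cite[\S3]{G1}. Hence
$\Fix(a)\neq\emptyset$. A component of $\Fix(a)$ of positive dimension is
totally geodesic and contains a closed geodesic, which would be
$a$-invariant. This gives \eqref{g1}.

Now use the fibration $\Omega N\to\Lambda_a\to N$. The set
$\pi_0(\Lambda_a)$ consists of the $a_*$-twisted conjugacy classes of
$\pi_1(N)$, so it maps onto the cokernel of $\id-a_*$ on $H_1(N,\Z)$. A
surjective endomorphism of a finitely generated abelian group is bijective,
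whence \eqref{g2}. If $N$ is $1$-connected, then $\Lambda_a$ is connected,
and therefore contractible. The connecting maps of the fibration are
$\pm(\id-a_*)$, whence \eqref{g3}.
\end{proof}

Until \S\ref{subsec:end}, and again in Sections~\ref{sec:sign} and
\ref{sec:low}, we assume that \emph{$M$ is $1$-connected, of dimension $d>0$,
and $a$ is an exceptional isometry of $M$, with fixed point $x$.}

\begin{lemma}
\label{lem:local}
\begin{enumerate}
\item \label{l1}
Let $c$ be a power of $a$, and let $N$ be the component of $\Fix(c)$ through
$x$. Then $N$ is the only $a$-invariant component of $\Fix(c)$, the map
$\id-a_*$ is bijective on $H_1(N,\Z)$, and $N$ is orientable.
\item \label{l2}
The differential $d_xa$ has no real eigenvalue. Hence $d=2m$ is even, and $a$
preserves the orientation.
\item \label{l3}
$M$ is spin.
\end{enumerate}
\end{lemma}

\begin{proof}
\eqref{l1} The restriction of $a$ to an invariant component has no invariant
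geodesic. So it has a fixed point, which must be $x$, and
Lemma~\ref{lem:grove}\eqref{g2} applies. The class
$w_1(N)\in\Hom(H_1(N,\Z),\F_2)$ is $a$-invariant. It vanishes on the image of
$\id-a_*$, and is thus zero.

\eqref{l2} The eigenvalue $1$ does not occur, since $x$ is isolated in
$\Fix(a)$. If $-1$ occurred, the component of $\Fix(a^2)$ through $x$ would be
a closed manifold of positive dimension, carrying a smooth involution with
exactly one fixed point. This is impossible \cite[(25.1)]{CF}.

\eqref{l3} The class $w_2(M)\in H^2(M,\F_2)=\Hom(\pi_2(M),\F_2)$ is
$a$-invariant, and $\id-a_*$ is onto on $\pi_2(M)$.
\end{proof}

The characteristic polynomial $P\in\Z[t]$ of $a_*$ on $\pi_k(M)\otimes\Q$
satisfies $P(1)=\pm1$. The cyclotomic polynomial of a prime power $p^j>1$
takes the value $p$ at $1$. Therefore,
\begin{equation}
\label{eq:roots}
\text{no eigenvalue of $a_*$ on $\pi_*(M)\otimes\Q$ has order $1$ or a prime
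power.}
\end{equation}

By \cite{GH}, $M$ is elliptic. We recall the numerical properties of elliptic
spaces, from \cite{H,FH}. Let $w_1\ge\dots\ge w_q$ be the degrees of the even
generators of the minimal model, and let $e_1-1\ge\dots\ge e_r-1$ be the
degrees of the odd ones. Then $r\ge q$, with equality if and only if
$\chi(M)\ne0$. Moreover, $e_i\ge2w_i$ for $i\le q$, and
\begin{equation}
\label{eq:dim}
d=\sum_{i\le q}(e_i-w_i)+\sum_{j>q}(e_j-1)\ \ge\ \sum_{i\le q}w_i+3(r-q)\, .
\end{equation}
In particular, $d\ge 2r$.

\subsection{Harmonic spinors.}
Let $h$ be any metric on $M$, and let $D$ be the Dirac operator of $h$, for
the unique spin structure. An orientation-preserving isometry $c$ of $h$ has
two lifts $\pm\widehat c$ to the spinor bundle. Put
\[
\ind(\widehat c)=\tr(\widehat c\mid\ker D^+)-\tr(\widehat c\mid\ker D^-)\, .
\]
If $\Fix(c)=\{x\}$, the Atiyah--Bott formula \cite[Theorem 8.35]{AB} has a
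single term, and gives
\begin{equation}
\label{eq:AB}
|\ind(\widehat c)|^2\cdot\det(\id-d_xc)=1\, .
\end{equation}
Detecting harmonic spinors by means of this formula is a known technique; see
for instance \cite{RRT}. The argument for Part~\eqref{s2} below is that of
Atiyah and Hirzebruch \cite{AH}.

\begin{prop}
\label{prop:spinor}
\begin{enumerate}
\item \label{s1}
Every metric preserved by $a$ has a non-zero harmonic spinor.
\item \label{s2}
No non-trivial smooth circle action commutes with $a$.
\item \label{s3}
The order of $a$ is finite.
\end{enumerate}
\end{prop}

\begin{proof}
Part \eqref{s1} follows from \eqref{eq:AB}, with $c=a$.

\eqref{s2} Let $\varphi_t$, $t\in\R/2\pi\Z$, be such an action. Together with
the closure of $\langle a\rangle$ in the isometry group, it generates a
compact abelian group. Choose a metric $h$ invariant under this group. The
group fixes $x$, and $T_xM$ is a sum of $m$ planes, on which $a\varphi_t$ acts
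by multiplication by complex numbers $\lambda_je^{ik_jt}$, with
$|\lambda_j|=1$. Some $k_j$ is non-zero, since the action is non-trivial and
$M$ is connected.

The fixed point $x$ of $a$ is nondegenerate, so $\Fix(a\varphi_t)=\{x\}$ for
small $t$. Lift $\varphi_t$ to a one-parameter group $\widehat\varphi_t$. By
\eqref{eq:AB},
\[
|\ind(\widehat a\,\widehat\varphi_t)|^2\cdot
\prod_{j=1}^m|1-\lambda_je^{ik_jt}|^2=1\, ,
\]
for small $t$. Both factors are real analytic functions on $\R$, so the
equality holds for all $t$. This is absurd, because the product has a zero.

\eqref{s3} Otherwise the closure of $\langle a\rangle$ would contain a circle.
\end{proof}

\subsection{Parallel spinors.}
We next exclude the equality case of the Lichnerowicz estimate.

\begin{lemma}
\label{lem:parallel}
No metric preserved by $a$ has a non-zero parallel spinor.
\end{lemma}

\begin{proof}
Let $h$ be such a metric. By Wang's theorem \cite{Wg}, every de Rham factor of
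$(M,h)$ has holonomy $SU(k)$, $Sp(k)$, $G_2$ or $\Spin(7)$. There is no flat
factor, since $M$ is compact and $1$-connected. The isometry $a$ permutes the
factors. Let $M_1,\dots,M_s$ be a cycle of this permutation, and let $b$ be
the isometry of $M_1$ induced by $a^s$. The determinant of $\id-b_*$ on
$\pi_j(M_1)\otimes\Q$ equals that of $\id-a_*$ on
$\pi_j(M_1\times\dots\times M_s)\otimes\Q$, which is $\pm1$. Hence $b_*$ has
no eigenvalue $\pm1$ on $\pi_*(M_1)\otimes\Q$.

For holonomy $SU(k)$ or $Sp(k)$, the space of parallel $2$-forms on $M_1$ has
dimension $1$ or $3$. For holonomy $G_2$, the space of parallel $3$-forms has
dimension $1$. In these cases, $b$ acts orthogonally on an odd-dimensional
subspace of $H^j(M_1,\R)$, with $j=2$ or $3$, and so has an eigenvalue $\pm1$
there. But $H^j(M_1,\R)$ embeds in $\Hom(\pi_j(M_1),\R)$ for $j\le3$, a
contradiction.

For holonomy $\Spin(7)$, the Betti numbers of $M_1$ satisfy
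$b_3+b_4^+=25+b_2+2b_4^-$; see \cite[Theorem 10.6.1]{J}. On the other hand,
$M_1$ is elliptic and $8$-dimensional. By \eqref{eq:dim}, its minimal model
has at most four even and four odd generators. Thus $b_3\le4$ and $b_4\le10$,
again a contradiction.
\end{proof}

\subsection{End of proof of Theorem~\ref{thm:main}.}
\label{subsec:end}
Lift $a$ to the universal cover, which is closed. Both hypotheses are
inherited; in case \eqref{main2}, lift the $a$-invariant vector field which
generates the action. An invariant geodesic of the lift projects to one of
$a$. So we may assume that $M$ is $1$-connected.

Suppose that $a$ is exceptional. Case \eqref{main2} contradicts
Proposition~\ref{prop:spinor}\eqref{s2}. In case \eqref{main1}, the given
metric has a non-zero harmonic spinor, by
Proposition~\ref{prop:spinor}\eqref{s1}. The formula
$D^2=\nabla^*\nabla+\frac14\mathrm{scal}$ of Lichnerowicz \cite{Li} shows that
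this spinor is parallel. This contradicts Lemma~\ref{lem:parallel}. \qed

\begin{proof}[Proof of Corollary~\ref{cor:main}]
Part \eqref{c1} is a special case of the theorem. For \eqref{c2}, recall that
a semisimple automorphism of a non-zero semisimple Lie algebra has a non-zero
fixed vector \cite{BM}. Hence $a$ commutes with a non-trivial one-parameter
group of isometries, and so with a circle in its closure.

For \eqref{c3}, the universal cover is $\R^k\times M'$, with $M'$ closed and
$1$-connected, and isometries respect this splitting \cite{CG}. Here
$\dim M'>0$, because $g$ is not flat. An exceptional isometry has a fixed
point, so one of its lifts preserves a totally geodesic slice
$\{y\}\times M'$. Part \eqref{c1}, applied to this slice, gives a
contradiction.
\end{proof}

\section{The signature of an exceptional isometry}
\label{sec:sign}

Let $n$ be the order of $a$. We compute the equivariant signature of $a$ in
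two ways: at the fixed point, and from the minimal model.

\subsection{Equivariant signatures.}
Let $H$ be a real Poincar\'e duality algebra of formal dimension $2l$, and let
$c$ be an automorphism of finite order which fixes the top class. The
hermitian form $i^l\int u\overline v$ on $H^l\otimes\C$ splits into
$c$-invariant positive and negative parts, $H^+$ and $H^-$. Set
\[
\sigma(c,H)=\bigl|\tr(c\mid H^+)-\tr(c\mid H^-)\bigr|\, .
\]
We write $\sigma(c,M)$ when $H=H^*(M,\R)$. If $\Fix(c)$ is finite, then
\cite[Theorem 6.27]{AB}
\begin{equation}
\label{eq:Gsign}
\sigma(c,M)=\Bigl|\sum_{y\in\Fix(c)}\ \prod_{j=1}^m
\cot\frac{\theta_j(y)}2\Bigr|\, ,
\end{equation}
where the $\theta_j(y)$ are the rotation angles of $d_yc$, in a decomposition
of $T_yM$ compatible with the orientation.

We need three standard properties of $\sigma$; compare \cite{CHS}. All
structures are assumed to be $c$-invariant.
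\begin{itemize}
\item[(S1)] $\sigma$ is multiplicative for tensor products.
\item[(S2)] If $H$ has a differential, and the top class is not a boundary,
then the cohomology is a Poincar\'e duality algebra with the same $\sigma$.
Indeed, the boundaries are isotropic, and their orthogonal consists of the
cycles.
\item[(S3)] If $H$ has a multiplicative filtration whose associated graded
satisfies Poincar\'e duality, then the latter has the same $\sigma$. Indeed,
after splitting the filtration, rescaling deforms one form to the other
through nondegenerate invariant forms.
\end{itemize}

\subsection{The pure model.}
\label{subsec:pure}
Choose a minimal model $\R[X]\otimes\bigwedge Y$ of $M$, with $X$ even and $Y$
odd, on which $a$ acts linearly on $X$ and on $Y$; see \cite{GHV}. Let
$K=(\R[X]\otimes\bigwedge Y,\partial)$ be the associated pure model. Thus
$\partial X=0$, and $\partial y$ is the component in $\R[X]$ of the
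differential of $y\in Y$. By \cite{H}, $H(K)$ is a finite-dimensional
Poincar\'e duality algebra of formal dimension $d$. It is the first term of
an equivariant multiplicative spectral sequence converging to $H^*(M,\R)$; see
\cite[\S32]{FHT}. The top class survives, so (S2) and (S3) give
\begin{equation}
\label{eq:pure}
\sigma(a,M)=\sigma(a,H(K))\, .
\end{equation}

\begin{prop}
\label{prop:identity}
The exceptional isometry $a$ satisfies
\begin{equation}
\label{eq:identity}
\frac{\det(\id+d_xa)}{\det(\id-d_xa)}=
\frac{\det(\id-a_*^2\mid\pi_{\rm odd}(M)\otimes\Q)}
{\det(\id-a_*^2\mid\pi_{\rm even}(M)\otimes\Q)}\, .
\end{equation}
\end{prop}

\begin{proof}
By \eqref{eq:Gsign}, the left side is $\sigma(a,M)^2$.

By \eqref{eq:roots}, $a$ has no real eigenvalue on $X$ or $Y$. So
$X\otimes\C$ has a basis of homogeneous eigenvectors $z_j,\overline z_j$, with
eigenvalues $\alpha_j,\overline\alpha_j$. Let $\beta_k,\overline\beta_k$ be
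the eigenvalues on $Y$. Choose $N\equiv1\pmod n$, so large that each $z_j^N$
is exact in $K\otimes\C$. Adjoin to $K$ a real space $U$ of odd generators,
with complex basis $u_j,\overline u_j$, and set $\partial u_j=z_j^N$ and
$a\,u_j=\alpha_ju_j$. Call the result $K'$.

Subtracting from $u_j$ a primitive of $z_j^N$ with eigenvalue $\alpha_j$, we
get an equivariant isomorphism $K'\cong K\otimes(\bigwedge U,0)$. On the other
hand, the sequence $z_j^N,\overline z_j^N$ is regular. Hence $K'$ is
equivariantly quasi-isomorphic to $(B\otimes\bigwedge Y,\partial)$, where
$B=\R[X]/(z_j^N,\overline z_j^N)$. The algebra $B\otimes\bigwedge Y$ satisfies
Poincar\'e duality. By \eqref{eq:dim}, its formal dimension equals that of
$H(K)\otimes\bigwedge U$. From (S1), (S2) and \eqref{eq:pure}, we infer that
\[
\sigma(a,M)\cdot\sigma(a,{\textstyle\bigwedge}U)=
\sigma(a,B)\cdot\sigma(a,{\textstyle\bigwedge}Y)\, .
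\]

On an exterior algebra with generators $u,\overline u$, the hermitian form has
opposite signs on $u$ and $\overline u$. Therefore
\[
\sigma(a,{\textstyle\bigwedge}U)=\prod_j|\alpha_j-\overline\alpha_j|\ne0\, ,
\qquad
\sigma(a,{\textstyle\bigwedge}Y)=\prod_k|\beta_k-\overline\beta_k|\, .
\]
In a factor $\C[z,\overline z]/(z^N,\overline z^N)$ of $B\otimes\C$, the form
is definite on the middle degree, which has the basis
$z^k\overline z^{N-1-k}$, $0\le k<N$. The trace of $a$ there is
$(\alpha^N-\alpha^{-N})/(\alpha-\alpha^{-1})=1$. So $\sigma(a,B)=1$. Since
$|\alpha-\overline\alpha|^2=(1-\alpha^2)(1-\overline\alpha^2)$, the result
follows.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:order}.}
Suppose that $a$ is exceptional. Since $\pi_*(M)\otimes\Q\neq0$, we see from
\eqref{eq:roots} that $n$ is not a prime power; in particular, $n\ne4$.

Let $n=2p$, with $p$ an odd prime. A diffeomorphism of order $p$ of a closed
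oriented manifold of positive dimension cannot have exactly one fixed point
\cite[Theorem 7.1]{AB}. By Lemma~\ref{lem:local}\eqref{l1}, it follows that
$x$ is isolated in $\Fix(a^p)$. Thus all eigenvalues of $d_xa$ have order
$2p$. By \eqref{eq:roots}, so do all eigenvalues on $\pi_*(M)\otimes\Q$. If
$\lambda$ has order $2p$, the norms of $1-\lambda$, $1+\lambda$ and
$1-\lambda^2$, from the $p$-th cyclotomic field to $\Q$, are $1$, $p$ and $p$.
Taking norms in \eqref{eq:identity}, we find that $d=r-q$. This contradicts
\eqref{eq:dim}.

Now let $n$ be odd, and let $\tau$ be the automorphism of the $n$-th
cyclotomic field which squares the $n$-th roots of unity. The characteristic
polynomials of $a_*$ on homotopy groups are rational, so they are also those
of $a_*^2$. Hence the right side of \eqref{eq:identity} is $1$. Put
$\delta=\det(\id-d_xa)>0$. Then
$\tau(\delta)=\delta\cdot\det(\id+d_xa)=\delta^2$. As $\tau$ has finite order,
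$\delta=1$.

The eigenvalues of $d_xa$, one from each conjugate pair, therefore give a
torsion point of the hypersurface
\[
Z=\Bigl\{t\in(\C^*)^m \ \Big|\ \prod_{j=1}^m(2-t_j-t_j^{-1})=1\Bigr\}\, .
\]
By Laurent's theorem \cite{La}, the torsion points of $Z$ lie in finitely many
translates of subtori contained in $Z$. On a translate of positive dimension,
some coordinate takes the value $1$, which is impossible on $Z$. So $Z$ has
finitely many torsion points. Since $n$ is the order of $d_xa$, it is bounded
in terms of $d$. \qed

\section{Low dimensions}
\label{sec:low}

To prove Theorem~\ref{thm:low}, we first reduce to two rational homotopy
types. We exclude one of them by Poincar\'e duality at the prime $3$, and the
other by the $G$-signature theorem.

\subsection{Rational homotopy types.}
By \eqref{eq:roots}, each $\pi_k(M)\otimes\Q$ has even dimension. If this
dimension is at most $6$, the eigenvalues of $a_*$ have orders among
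\[
6\quad(\text{degree }2),\qquad 10,\ 12\quad(\text{degree }4),\qquad
14,\ 18\quad(\text{degree }6),
\]
where the degree is that of the cyclotomic polynomial.

\begin{lemma}
\label{lem:types}
Under the hypotheses of Theorem~{\em\ref{thm:low}}, one of the following
holds.
\begin{itemize}
\item[(A)] $d=8$. The minimal model has four generators of degree $2$ and four
of degree $3$, and the eigenvalues of $a$ on $H^2(M,\Q)$ have order $12$.
\item[(B)] $d=6$. The minimal model has two generators, both of degree $3$,
and the eigenvalues of $a$ on $H^3(M,\Q)$ have order $6$.
\end{itemize}
\end{lemma}

\begin{proof}
If $\chi(M)=0$, then $r-q\ge2$ and $d\le8$. By \eqref{eq:dim}, $q>0$ would
give $d\ge10$. So $q=0$, and we are in case (B).

Assume that $\chi(M)\ne0$, that is, $r=q$. All degrees have even multiplicity,
so $4$ divides $d$, and $d\le12$. Hence
\begin{equation}
\label{eq:twelve}
\sum_i w_i\le12\qquad\text{and}\qquad 2(e_1-w_1)+\sum_{i>2}w_i\le12\, .
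\end{equation}
Choose bases of homogeneous eigenvectors in $X\otimes\C$ and $Y\otimes\C$. Let
$z$ be one of the even basis elements, with degree $w$ and eigenvalue
$\alpha$. Since $\C[X]/(\partial Y)$ is finite-dimensional, some power $z^k$,
with $k\ge2$, occurs in some $\partial y$. Thus $\alpha^k$ is an eigenvalue in
degree $kw-1$, and $e_1\ge kw$.

If $w=w_1$ and $\alpha$ has order $6$, then \eqref{eq:roots} forces $k\ge5$,
which contradicts \eqref{eq:twelve}. So the degree $w_1$ has multiplicity at
least $4$, and therefore $w_1=2$. Either $q=6$, and the eigenvalues on $X$
have order $14$ or $18$; or $q=4$, and they have order $10$ or $12$.

In the first case, \eqref{eq:roots} forces $k\ge3$, contradicting
\eqref{eq:twelve}. In the second case, $(e_1,\dots,e_4)$ is $(6,6,4,4)$ or
$(4,4,4,4)$. For $(6,6,4,4)$, the eigenvalues in degree $5$ have order $6$. As
$\partial$ is injective on $Y$, they are products of three eigenvalues on $X$.
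But such a product has order dividing $10$, or order divisible by $4$. We are
left with $(4,4,4,4)$. Then $k=2$, and \eqref{eq:roots} excludes the order
$10$.
\end{proof}

In both cases $6$ divides $n$. Write $n=3^jn'$, with $n'$ prime to $3$.

\subsection{Case (A).}
Let $\zeta=e^{\pi i/6}$. Choose eigenvectors $z_k\in H^2(M,\C)$ with
eigenvalues $\zeta^k$, for $k=1,5,7,11$. The kernel of
$\Sym^2H^2\to H^4$ is dual to $\pi_3(M)\otimes\C$. The mixed products
$z_kz_l$ have eigenvalues of order $1$, $2$ or $3$. By \eqref{eq:roots}, the
kernel is therefore spanned by the four squares $z_k^2$.

Put $b=a^{3^j}$, of order $n'$. Modulo $3$, we have
$\id-b_*\equiv(\id-a_*)^{3^j}$. Hence $\id-b_*$ is bijective on
$\pi_k(M)\otimes\Z_{(3)}$, and this module has no non-zero $b$-invariants.
Consider Whitehead's exact sequence \cite{Wh},
\[
\pi_4(M)\longrightarrow H_4(M)\longrightarrow H_4(K(\pi_2(M),2))
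\longrightarrow\pi_3(M)\, .
\]
After localizing at $3$, taking $b$-invariants is exact. So the middle map is
an isomorphism on localized invariants. Dualize over the discrete valuation
ring $R=\Z_{(3)}[i]$, and set $L=H^2(M,R)$. We find that the cup product gives
an isomorphism
\begin{equation}
\label{eq:cup}
(\Sym^2L)^b\ \cong\ (H^4(M,R)/\text{torsion})^b\, .
\end{equation}
The right side is an orthogonal direct summand for the intersection form,
since $n'$ is invertible in $R$. Thus the form is unimodular on it.

Now $L=U\oplus U'$, where $U$ and $U'$ are the eigenmodules of $b$, for the
eigenvalues $\pm i$. Over $\C$, they are spanned by $z_1,z_5$ and by
$z_7,z_{11}$. The left side of \eqref{eq:cup} is $U\otimes U'$. The element
$c=a^4$ satisfies $c^2+c+1=0$ on $L$, and $R[t]/(t^2+t+1)$ is a discrete
valuation ring. Hence $U$ has an $R$-basis $u,cu$, and $U'$ has an $R$-basis
$u',cu'$.

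Products of two elements of $U$ are multiples of $z_1z_5$, so they are fixed
by $c$. Modulo torsion, this gives $u^2=(cu)^2=(u+cu)^2$. Setting
$\xi=-u\cdot cu$, we get $u^2=(cu)^2=2\xi$. Define $\xi'$ in the same way from
$u'$. The Gram matrix of the intersection form on $U\otimes U'$ is then
\[
\kappa\cdot\begin{pmatrix}2&-1\\-1&2\end{pmatrix}\otimes
\begin{pmatrix}2&-1\\-1&2\end{pmatrix},\qquad\text{where}\quad
\kappa=\int_M\xi\xi'\in R\, .
\]
Its determinant is $3^4\kappa^4$, which is not a unit. This excludes case (A).

\subsection{Case (B).}
We will use Smith theory, so we must first control the torsion.

\begin{lemma}
\label{lem:torsion}
In case {\em (B)}, $H^*(M,\F_3)$ has total dimension $4$.
\end{lemma}

\begin{proof}
The group $T=\pi_2(M)$ is finite. By Poincar\' e duality, it is enough to show
that $T/3T=0$. Cohomology will have $\F_3$-coefficients.

Let $M\to P$ be the Postnikov section with homotopy groups $\pi_2(M)$ and
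$\pi_3(M)$. Since $H^5(M)=0$, the space $H^5(P)$ is a quotient of
$H^5(P,M)=\Hom(\pi_4(M),\F_3)$. So $a$ does not have the eigenvalue $1$ on
$H^5(P)$.

Consider the Serre spectral sequence of $K(\pi_3(M),3)\to P\to K(T,2)$. Here
$E_\infty^{0,3}=\Hom(H_3(M,\Z),\F_3)$. Hence the subspace
\[
S=\Hom(T,\F_3)\otimes\Hom(H_3(M,\Z),\F_3)\subset E_2^{2,3}
\]
consists of permanent cycles. The only differential which could hit it is
$d_2\colon E_2^{0,4}\to E_2^{2,3}$. This vanishes, because the fibration is
pulled back from the path fibration over $K(\pi_3(M),4)$. So $S$ is an
equivariant subquotient of $H^5(P)$.

By duality, the torsion subgroup of $H_3(M,\Z)$ is $\Ext(T,\Z)$. The second
factor of $S$ therefore maps equivariantly onto $T[3]$, the kernel of $3$ on
$T$. The modules $T[3]$ and $T/3T$ have the same composition factors, and the
first factor of $S$ is dual to $T/3T$. If $T/3T\ne0$, then $a$ has the
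eigenvalue $1$ on $S$, a contradiction.
\end{proof}

Let $c$ generate the subgroup of order $3^j$ of $\langle a\rangle$. It is an
even power of $a$, and it acts on $H^3(M,\Q)$ with order $3$. Reading off the
signatures from $H^3$, we get
\begin{equation}
\label{eq:root3}
\sigma(a,M)=\sigma(c,M)=\sqrt3\, .
\end{equation}
Let $F$ be the fixed set of $a^{n/3}$. Its components are orientable, of
dimension $0$, $2$ or $4$. By Smith theory \cite{Br} and
Lemma~\ref{lem:torsion}, $H^*(F,\F_3)$ has dimension at most $4$. Also,
$\chi(F)$ is the Lefschetz number of $a^{n/3}$.

\emph{Suppose that $j=1$.} Then $F=\Fix(c)$ and $\chi(F)=3$. So $H^*(F,\F_3)$
has dimension $3$, and lies in even degrees. By
Lemma~\ref{lem:local}\eqref{l1}, $F$ cannot have exactly two components. If it
has three, they are points, and \eqref{eq:Gsign} gives
$\sigma(c,M)\le3\cot^3(\pi/3)=1/\sqrt3$. If $F$ is connected, it is a
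$4$-manifold of signature $\pm1$. The Euler class of its normal bundle is
rationally zero, since it comes from $H^2(M,\Q)=0$. The $G$-signature theorem
\cite[Theorem 6.12]{AS} then gives $\sigma(c,M)=\cot(\pi/3)=1/\sqrt3$. Both
results contradict \eqref{eq:root3}.

\emph{Suppose that $j\ge2$.} Now $6$ divides $n/3$, so $\chi(F)=0$. As
$F\ne\emptyset$, some component has non-zero odd cohomology modulo $3$. By
duality, this component already contributes at least $4$ to
$\dim H^*(F,\F_3)$. Hence $F$ is connected. It is either a torus, or a
$4$-manifold with first Betti number $1$. In the latter case $\id-a_*$ could
not be bijective on $H_1(F,\Z)$. So $F$ is a torus, by
Lemma~\ref{lem:local}\eqref{l1}.

By uniformization, $a$ acts on $F$ as a rotation of a flat torus. It has a
single fixed point, so the angle is $\pm\pi/3$. Therefore $c$ has three fixed
points, $x$, $x'$ and $x''$, all in $F$. It rotates $F$ by the same angle
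$\pm2\pi/3$ at each of them, and $a$ interchanges $x'$ and $x''$.

Let $\phi_1,\phi_2\in(0,\pi)$ be the rotation angles of $a$ normal to $F$ at
$x$. By \eqref{eq:Gsign} and \eqref{eq:root3},
$\cot(\phi_1/2)\cot(\phi_2/2)=1$, that is, $\phi_1+\phi_2=\pi$. Since $c$ is
an even power of $a$, its two normal angles at $x$ agree up to sign. They have
order $3^j$, as does $d_xc$. Changing the generator $c$, we may assume that
they are $\pm2\theta$, where $\theta=\pi/3^j$.

The map $c^3$ fixes $F$. Give the normal bundle of $F$ the complex structure
in which $c^3$ acts as the non-real scalar $e^{6i\theta}$. Then $a$ is complex
linear, and $c$ acts at $x$ as the scalar $e^{2i\theta}$. At both $x'$ and
$x''$, the eigenvalues of $c$ are $e^{2i(\theta+s\pi/3)}$ and
$e^{2i(\theta+t\pi/3)}$, for some $s,t\in\{0,\pm1\}$. Applying
\eqref{eq:Gsign} and \eqref{eq:root3} to $c$, we obtain $|\Sigma|=3$, where
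\[
\Sigma=\cot^2\theta+2\cot\Bigl(\theta+\frac{s\pi}3\Bigr)
\cot\Bigl(\theta+\frac{t\pi}3\Bigr)\, .
\]

We check that this is impossible. Since $0<\theta\le\pi/9$, we have
\[
\cot^2\theta>7,\qquad 0<\cot(\theta+\pi/3)<0.6,\qquad
-1.2<\cot(\theta-\pi/3)<0\, .
\]
So $\Sigma>5$, unless $\{s,t\}=\{0,-1\}$. In that case, if $j\ge3$, then
$\cot\theta>8$, and $\Sigma>8\,(8-2.4)$. If $j=2$, then
$\pi/3-\theta=2\theta$, and $\Sigma=\cot^2\theta-2\cot\theta\cot2\theta=1$.
This excludes case (B), and completes the proof of Theorem~\ref{thm:low}. \qed

\section{A periodic map which looks exceptional}
\label{sec:example}

The following example shows that the conclusions of Lemma~\ref{lem:grove}, even
for all fixed sets of powers of $a$, are not contradictory for periodic
homeomorphisms. We use the classical description of Kervaire manifolds by
means of Brieskorn singularities; see \cite{Mi}.

\begin{prop}
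\label{prop:example}
There is a homeomorphism $A$ of $S^3\times S^3$, of order $6$, with the
following properties.
\begin{enumerate}
\item \label{e1}
$A$ has exactly one fixed point, and is smooth elsewhere.
\item \label{e2}
$\Fix(A^2)$ and $\Fix(A^3)$ are finite.
\item \label{e3}
$\id-A_*$ is bijective on $\pi_k(S^3\times S^3)$, for all $k$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $V=\{y^2+z^3+uv=1\}\subset\C^4$. By \cite[\S\S8--9]{Mi}, $V$ is the
interior of a compact $2$-connected manifold, with $H_3=\Z^2$, whose boundary
is a homotopy $5$-sphere. This boundary is diffeomorphic to $S^5$. Attaching
a disc gives a $2$-connected closed $6$-manifold with $b_3=2$, which is
$S^3\times S^3$ \cite{Wl}. So $V$ is diffeomorphic to the complement of a
point in $S^3\times S^3$.

With $\eta=e^{\pi i/3}$, put
\[
A(y,z,u,v)=(-y,\ \eta^2z,\ \eta u,\ \eta^{-1}v)\, ,
\]
and extend $A$ to the one-point compactification of $V$. On $V$, the maps $A$,
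$A^2$ and $A^3$ have $0$, $2$ and $3$ fixed points, respectively. This gives
\eqref{e1} and \eqref{e2}.

The intersection of $V$ with a large ball is an $A$-invariant compact
deformation retract, without fixed points. By the Lefschetz theorem, $A_*$ has
trace $1$ on $H_3=\pi_3$. Being of finite order, it has characteristic
polynomial $t^2-t+1$, so $\id-A_*$ is bijective on $\pi_3$. Finally,
$S^3\times S^3$ is an $H$-space, and composition defines an isomorphism
\[
\pi_3(S^3\times S^3)\otimes\pi_k(S^3)\longrightarrow\pi_k(S^3\times S^3)\, .
\]
Under it, $A_*$ corresponds to $A_*\otimes\id$. This gives \eqref{e3}.
\end{proof}

\end{document}
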